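\documentclass[12pt, a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\PaB}{\mathrm{PaB}}

\begin{document}
\title{Classification of pointed quantum groups by Poisson groups.\\
The Etingof--Kazhdan equivalence without a formal parameter}
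\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be a subgroup of $\C$ containing no nonzero integer. We consider all pointed complex Hopf algebras whose grouplike elements commute and act locally finitely by conjugation, with eigenvalues in $e^{2\pi iL}$. We prove that their category is equivalent to the category of pointed Poisson Hopf algebras satisfying the logarithmic form of the same conditions. No assumption is made on generators, on growth, or on semisimplicity of the action. It follows that the category of such Hopf algebras with eigenvalues in $q^{\Z}$ is the same for every $q$ which is not a root of unity. Those of finite Gelfand--Kirillov dimension whose grouplike elements form a lattice are classified by connected solvable Poisson algebraic groups.
\end{abstract}

\section{Introduction}

In Drinfeld's formal setting, a quantum group is a topological Hopf algebra over $\C[[\hbar]]$ which deforms an enveloping algebra or, dually, the algebra of functions on a group. Its first-order term is a Lie bialgebra, or a Poisson group. Etingof and Kazhdan \cite{EK1,EK2} showed that formal quantum groups are equivalent to Lie bialgebras over $\C[[\hbar]]$. This equivalence underlies the classification carried out by Stolin and Pop \cite{SP} for $sl(n)$ and continued in \cite{KPS} for the other simple Lie algebras.

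Many quantum groups in use are ordinary Hopf algebras with numerical parameters. The equivalence does not apply to them. Its formulas are power series, and a given Hopf algebra does not come with a degeneration to a commutative one. Our purpose is to prove the equivalence for ordinary pointed Hopf algebras, away from roots of unity.

We work over $\C$. A Hopf algebra is \emph{pointed} if its simple comodules are one-dimensional, and we write $\Gamma$ for its group of grouplike elements. A \emph{Poisson Hopf algebra} is a commutative Hopf algebra with a Poisson bracket preserved by the coproduct. Put $\e(\lambda)=e^{2\pi i\lambda}$ and fix an additive subgroup
\[L\subset\C,\qquad L\cap\Z=0.\]
We compare two categories.
\begin{itemize}
\item $\cH_L$ consists of the pointed Hopf algebras in which $\Gamma$ is abelian and each $\Ad\gamma$, $\gamma\in\Gamma$, is locally finite with eigenvalues in $\e(L)$.
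\item $\cP_L$ consists of the pointed Poisson Hopf algebras in which $\{\Gamma,\Gamma\}=0$ and each $D_\gamma=\gamma^{-1}\{\gamma,\cdot\}$ is locally finite with eigenvalues in $L$.
\end{itemize}
Every free abelian subgroup of $\C^*$ has the form $\e(L)$, as one sees by choosing logarithms of a basis. So for a finitely generated Hopf algebra a suitable $L$ exists as soon as the group generated by the eigenvalues contains no root of unity other than $1$. The Drinfeld--Jimbo algebras at non-roots of unity, their Borel subalgebras and all enveloping algebras are examples.

Our main result, Theorem \ref{main}, is the following.
\begin{quote}\itshape
There is an equivalence of categories $\cQ:\cP_L\to\cH_L$. It preserves the underlying vector space, the group $\Gamma$ and the coradical filtration, and $\Ad\gamma=\e(D_\gamma)$.
\end{quote}
In particular, every Hopf algebra in $\cH_L$ has a classical limit and is determined by it. Corollary \ref{indep} shows that the classification does not depend on the value of the parameter $q$. Corollary \ref{groups} treats finite Gelfand--Kirillov dimension.

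The closest earlier result is that of Etingof and Gelaki \cite{EG}, who treated the case of trivial $\Gamma$, where the series terminate. Andruskiewitsch and Schneider \cite{AS}, and Andruskiewitsch and Angiono \cite{AA}, classified pointed domains of finite Gelfand--Kirillov dimension with positive or generic diagonal braiding. They found variants of the Drinfeld--Jimbo algebras. Their hypotheses exclude primitive elements and Jordan blocks, which we allow, although \cite{AA} permits some roots of unity which we exclude.

The use of the Knizhnik--Zamolodchikov (KZ) equation at a numerical parameter goes back to Drinfeld \cite{D} and to Kazhdan and Lusztig \cite{KL}. Schechtman and Varchenko \cite{SV1,SV2} related hypergeometric local systems both to Lie algebras and to quantum groups. The factorizable $\mathcal D$-modules of \cite{KhS} and the perverse sheaves of \cite{KaS} suggest a Riemann--Hilbert correspondence for graded Hopf algebras. Our proof follows this suggestion, but does not use those constructions.

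Instead we start from the description of Hopf algebras by their nerves, due to Pulmann and \v Severa \cite{PS}, which is recalled in Section 2. Three difficulties arise once the formal parameter is gone. The passage from classical to quantum structures must be inverted (Section 3). The map which defines the coproduct must remain invertible (Sections 4 and 5). Finally, the braid group representations attached to an arbitrary object of $\cH_L$ must be shown to come from the KZ equation (Section 5). Section 6 deals with finite-dimensional Lie bialgebras. We use the standard facts on pointed Hopf algebras from \cite{M}.

\section{Description of the nerve}

Let $\mathsf B$ be the braided monoidal category freely generated by a commutative algebra $\bullet$. Its morphisms are composed of braids, multiplications and units. A \emph{word} on a finite set $I$ is a parenthesized product in which each element of $I$ occurs once. It determines an object of $\mathsf B$. The words on $I$, with braids joining equal letters, form a connected groupoid $\PaB(I)$ whose vertex groups are pure braid groups.

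Let $\ft_I$ be the Lie algebra with generators $t_{ij}=t_{ji}$, $i\ne j\in I$, called \emph{chords}. Its relations are $[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=0$ for distinct indices. For disjoint $J,K\subset I$ put
\[t_J=\sum_{\{i,j\}\subset J}t_{ij},\qquad t_{J,K}=t_{J\cup K}-t_J-t_K .\]
The three terms of the last expression commute.

\begin{defn}
A \emph{quantum system} is a braided lax monoidal functor $N$ from $\mathsf B$ to vector spaces. We denote its monoidal structure by $x\boxtimes y$ and put $N_n=N(\bullet^{\otimes n})$.

A \emph{classical system} is a symmetric lax monoidal functor $I\mapsto N_I$, $f\mapsto f_*$, from finite sets with disjoint union to vector spaces, together with actions of $\ft_I$ on $N_I$ such that:

(i) $t_{ij}f_*=f_*t_{f^{-1}(i),f^{-1}(j)}$, and $f_*t_{ab}=0$ whenever $f(a)=f(b)$;

(ii) $\boxtimes:N_I\otimes N_J\to N_{I\sqcup J}$ commutes with $\ft_I$ and $\ft_J$, and $t_{I,J}$ kills its image.

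\noindent Here we put $N_n=N_{\{1,\dots,n\}}$. In both cases the unit maps $\C\to N_0\to N_1$ are required to be bijective.
\end{defn}

Each $N_n$ is an algebra. In the quantum case its product comes from the braided tensor product algebra $\bullet^{\otimes n}$. For $a\in N_2$ and $i<j$, let $a^{ij}\in N_n$ be obtained by inserting units in all places other than $i$ and $j$. A system is a \emph{nerve} if all the maps
\[\mu_n:N_2^{\otimes(n-1)}\to N_n,\qquad a_1\otimes\dots\otimes a_{n-1}\mapsto a_1^{12}a_2^{23}\cdots a_{n-1}^{n-1,n}\]
are bijective.

\begin{thm}[Pulmann--\v Severa \cite{PS}]\label{nerve}
The functor $N\mapsto N_2$ is an equivalence from quantum nerves to Hopf algebras with bijective antipode, and from classical nerves to Poisson Hopf algebras. The coproduct is $\Delta a=\mu_3^{-1}(a^{13})$, and the antipode is the crossing of the two strands. The bracket is $\{a,b\}=f_*t_{23}(a\boxtimes b)$, where $f(1)=f(3)=1$ and $f(2)=f(4)=2$.
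\end{thm}

We need the inverse functors explicitly. Give a Hopf algebra $H$ the coaction $\Delta$ and the action $h\cdot a=h_{(1)}aS(h_{(2)})$. It becomes a commutative algebra in the category of left Yetter--Drinfeld modules, where the braiding is $x\otimes y\mapsto x_{(-1)}\cdot y\otimes x_{(0)}$. The nerve $N(H)_n$ is the space of coinvariants in $H^{\otimes n}$, and $\boxtimes$ is the tensor product. We identify $H$ with $N(H)_2$ by $a\mapsto S(a_{(1)})\otimes a_{(2)}$.

For a Poisson Hopf algebra $P$, the nerve $N(P)_I$ is the space of coinvariants in $P^{\otimes I}$, and $f_*$ multiplies the factors in each fibre of $f$. Put $h\triangleright a=\{h_{(1)},a\}S(h_{(2)})$ and extend $h\triangleright$ to tensor powers by the Leibniz rule. Then $t_{ij}$ acts on the factors $i,j$ by
\begin{equation}\label{chord}
t(a\otimes b)=a_{(2)}\otimes(a_{(1)}\triangleright b)+(b_{(1)}\triangleright a)\otimes b_{(2)}.
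\end{equation}
This is the action of the Casimir tensor of the classical double. It is also the first-order term of the squared braiding for the Hopf algebra $P[\hbar]/(\hbar^2)$ with product $ab+\frac\hbar2\{a,b\}$.

Let $A$ be a Hopf algebra or a Poisson Hopf algebra. By a \emph{filtration} of $A$ we mean one which is compatible with all the operations and is of one of two kinds. Either it is increasing, exhaustive and indexed by $\Z_{\ge0}$, or $A$ is graded and the filtration is graded and finite in each degree. All structure maps of $N(A)$ are composed of the operations of $A$. So are the maps $\mu_n^{-1}$; for instance, $\mu_3^{-1}$ is the restriction of $a\otimes b\otimes c\mapsto\varepsilon(a)bc_{(1)}\otimes c_{(2)}$. Hence a filtration of $A$ induces one of $N(A)$, and
\begin{equation}\label{gr}
\gr N(A)=N(\gr A).
\end{equation}

Suppose that $A=\bigoplus_{d\ge0}A_d$ is graded, with $A_0=\C\Gamma$ commutative and, in the Poisson case, Poisson commutative. Let $p$ be the projection onto $A_0$. We say that $a$ has \emph{colour} $\gamma$ if $(1\otimes p)\Delta a=a\otimes\gamma$. The action and the left coaction preserve colours, and multiplication multiplies them. So the nerve is graded by degree and by the colours of its strands. We call $A$ \emph{finitely graded} if each $A_d$ has finite rank over $\C\Gamma$. In that case the homogeneous components of $A^{\otimes n}$ are finite-dimensional.

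The following identities do not require the nerve condition. We write $\sigma_i$ for the crossing of strand $i$ over strand $i+1$.

\begin{lem}\label{identities}
In every quantum system:

(a) insertions of units and multiplications of neighbouring strands are algebra homomorphisms;

(b) $a^{i,i+1}$ commutes with $b^{j,j+1}$ for $i\ne j$, and $\sigma_1$ is an anti-automorphism of $N_2$;

(c) $\sigma_i$ acts on $a_1^{12}\cdots a_{n-1}^{n-1,n}$ by replacing the factors $a_{i-1}^{i-1,i}\,a_i^{i,i+1}\,a_{i+1}^{i+1,i+2}$ with
\[a_{i-1}^{i-1,i+1}\,(\sigma_1a_i)^{i,i+1}\,a_{i+1}^{i,i+2},\]
where factors with indices out of range are omitted.
\end{lem}

\begin{proof}
Part (a) follows from the commutativity of $\bullet$. To form a product, one places the factors side by side and carries each strand to its position, with strands of earlier factors passing over those of later ones. Strands in the same position are then multiplied, so crossings between them can be ignored. With this description, the two sides of (c) are the same morphism of $\mathsf B$.

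Let $\beta=\sigma_2\sigma_1\sigma_3\sigma_2$ be the braiding of two pairs of strands. It takes $a\boxtimes b$ to $b\boxtimes a$. The two products in (b) differ by $\beta$, so they are equal. The elements $\sigma_1(ab)$ and $\sigma_1(b)\sigma_1(a)$ are obtained from $a\boxtimes b$ by the braids $\beta\sigma_2$ and $\sigma_2\sigma_1\sigma_3\beta=\sigma_1\sigma_3\beta\sigma_2$, followed by multiplication of the strands $1,2$ and $3,4$. So they are equal too.
\end{proof}

\section{Monodromy of classical systems}

\begin{defn}
A $\ft_I$-module is \emph{admissible} if it is a union of finite-dimensional submodules and all eigenvalues of all $t_J$, $J\subset I$, lie in $L$.
\end{defn}

The eigenvalues of the $t_{J,K}$ then lie in $L$ as well. Admissibility is preserved by restriction to a subset of $I$. It is also preserved by \emph{cabling} along a map $f:I\to J$, in which $t_{ij}\in\ft_J$ acts as $t_{f^{-1}(i),f^{-1}(j)}$.

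Call an operator on a finite-dimensional space \emph{non-resonant} if no two of its eigenvalues differ by a nonzero integer. Operators with eigenvalues in $L$ are non-resonant. For non-resonant $X$ and $Y$, the equation
\[F'=\Big(\frac Xz+\frac Y{z-1}\Big)F\]
has unique solutions $F_0=h_0(z)z^X$ and $F_1=h_1(z)(1-z)^Y$ on $(0,1)$, where $h_k$ is holomorphic at $k$ and $h_k(k)=1$. Put $\Phi(X,Y)=F_1^{-1}F_0$. This operator is natural in the pair $(X,Y)$, and it equals $1$ if $X$ and $Y$ commute. The function $\Phi(sX,sY)$ is meromorphic in $s\in\C$ and regular wherever $sX$ and $sY$ are non-resonant. Its Taylor series at $0$ is Drinfeld's associator \cite{D}.

An admissible module $M$ gives a representation $Z(M)$ of $\PaB(I)$, with the space $M$ at every word. The rebracketing $(JK)R\to J(KR)$ acts by $\Phi(t_{J,K},t_{K,R})$, and the braiding $JK\to KJ$ acts by $e^{\pi it_{J,K}}$. This is the monodromy of the KZ equation
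\begin{equation}\label{KZ}
dF=\sum_{\{i,j\}\subset I}t_{ij}\,d\log(z_i-z_j)\,F .
\end{equation}
More precisely, each word determines an asymptotic zone in which (\ref{KZ}) has logarithmic poles along a normal crossing divisor. The residues are the $t_J$, with $J$ running over the brackets of the word. They are non-resonant, so each zone has a normalized fundamental solution, and $Z(M)$ compares these solutions \cite{D,DP}. A representation of $\PaB(I)$ is called \emph{admissible} if it is isomorphic to some $Z(M)$.

\begin{prop}\label{RH}
(a) The subrepresentations of $Z(M)$ are the $Z(M')$, where $M'$ is a submodule of $M$. The functor $Z$ is fully faithful.

(b) Admissible representations are closed under subquotients, directed unions and extensions.
\end{prop}

\begin{proof}
(a) We may assume that $\dim M<\infty$. A subrepresentation is a flat subbundle of the trivial bundle with connection (\ref{KZ}), and we must show that it is constant. Exterior powers of $M$ are admissible, so we may assume that the subbundle has rank one.

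Fix all variables except $z=z_i$, and let $\varphi(z)$ be a nonzero multivalued flat section of the subbundle. Near $z_j$ we have $\varphi=h(z)(z-z_j)^{t_{ij}}v$, where $h(z_j)=1$ and $v$ is an eigenvector of $\e(t_{ij})$. Since $\e$ is injective on $L$, the operator $t_{ij}$ is a polynomial in $\e(t_{ij})$. Hence $t_{ij}v=a_jv$ with $a_j\in L$. Therefore
\[\psi(z)=\varphi(z)\prod_{j\ne i}(z-z_j)^{-a_j}\]
is entire. By the same argument, near infinity $\psi$ is $z^{b-\sum a_j}$ times a holomorphic vector, where $b\in L$ is an eigenvalue of $\sum_jt_{ij}$. The exponent lies in $L\cap\Z=0$, so $\psi$ is constant.

Thus the subbundle is independent of every variable. A constant flat subbundle is stable under all $t_{ij}$. Full faithfulness follows by applying this to the graph of a morphism.

(b) The claims about subquotients and unions follow from (a). Pure braid groups are finitely generated, so an extension of locally finite representations is locally finite. It is therefore enough to consider an extension of $Z(M'')$ by $Z(M')$ with $M'$ and $M''$ finite-dimensional. It is given by a class in $H^1$ of the local system (\ref{KZ}) for the admissible module $\mathrm{Hom}(M'',M')$.

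We use the theorem of Esnault, Schechtman and Viehweg \cite{ESV}; see also \cite{STV}. It concerns a flat logarithmic connection with constant matrix residues on the complement of a projective hyperplane arrangement. Suppose that, for each intersection of hyperplanes, the sum of the residues along the hyperplanes containing it has no nonzero integer eigenvalue. Then the cohomology of the local system is computed by logarithmic forms with constant coefficients.

In our case these sums are, up to sign, $\sum t_{J_k}$ for disjoint subsets $J_k$, and $\sum t_{J_k}-t_I$ at infinity. Their eigenvalues lie in $L$. So the class is represented by a form $\sum c_{ij}\,d\log(z_i-z_j)$ with constant $c_{ij}$. The extension is then the monodromy of an equation (\ref{KZ}) on $M'\oplus M''$ with block triangular residues. Flatness means that these residues define a $\ft_I$-module, and this module is admissible.
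\end{proof}

Admissible modules clearly have the closure properties in (b) too. A system is \emph{admissible} if all the modules, or all the representations, which it determines are admissible.

\begin{thm}\label{transport}
The functors $Z$ define an equivalence from admissible classical systems to admissible quantum systems. It does not change the spaces, the product $\boxtimes$, or the maps which insert units or multiply the strands within a bracket. A family of subspaces is stable under the chords and the maps $f_*$ if and only if it defines a subfunctor on $\mathsf B$.
\end{thm}

\begin{proof}
Let $N$ be an admissible classical system. Multiply all chords by a formal variable $s$. Drinfeld's construction then gives a quantum system over $\C[[s]]$, as in \cite{PS}. Each axiom, evaluated on a given vector, is an identity between the Taylor series of two meromorphic functions of $s$ with values in a finite-dimensional space. These functions are regular at $s=1$. So the axioms hold at $s=1$, and $Z(N)$ is a quantum system.

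Conversely, let $N'$ be an admissible quantum system. By Proposition \ref{RH}(a), its restriction to $\PaB(I)$ is $Z(N_I)$ for a module $N_I$ which is unique up to unique isomorphism.

Let $f:I\to J$ be a map, and choose a word on each fibre. Substitution of these words is a functor $\PaB(J)\to\PaB(I)$. On rebracketings and braidings one sees that it pulls $Z(N_I)$ back to $Z$ of the cabled module. Multiplication of the fibres is a morphism from this representation to $Z(N_J)$. By full faithfulness it is given by one $\ft_J$-linear map $f_*$.

Since $\bullet$ is commutative, $f_*$ is unchanged by pure braids within a fibre. By full faithfulness again, it kills the chords within a fibre. Hence it does not depend on the chosen words. This gives axiom (i) and the identity $(gf)_*=g_*f_*$.

In the same way, $\boxtimes$ is independent of the words and commutes with $\ft_I$ and $\ft_J$. The category of vector spaces is symmetric. So $x\boxtimes y$ and $(x\boxtimes y)\boxtimes z$ are fixed by all pure braids of their two or three cables. Therefore they are killed by the chords between these cables. This gives (ii), and it shows that $\boxtimes$ is symmetric and associative. Thus $N$ is a classical system and $Z(N)\cong N'$. The assertions about morphisms and subspaces follow from Proposition \ref{RH}(a).
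\end{proof}

We refer to the equivalence, in either direction, as \emph{transport}. It preserves gradings and filtrations, and commutes with quotients and with $\gr$. However, it changes the maps $\mu_n$, because they involve rebracketing. Over $\C[[s]]$ these maps would stay invertible automatically. Here their invertibility has to be proved.

\begin{defn}
A Hopf algebra with bijective antipode, or a Poisson Hopf algebra, is \emph{regular} if its nerve is admissible and the transported system is again a nerve.
\end{defn}

By Theorems \ref{nerve} and \ref{transport}, transport gives an equivalence $\cQ$ from regular Poisson Hopf algebras to regular Hopf algebras. It preserves the underlying vector spaces and linear maps.

\begin{lem}\label{conj}
Let $P$ be a regular Poisson Hopf algebra whose grouplike elements Poisson commute. Then $\C\Gamma$, with its usual structure, is a Hopf subalgebra of $\cQ(P)$. Each $D_\gamma$ is locally finite with eigenvalues in $L$, and $\Ad\gamma=\e(D_\gamma)$ on $\cQ(P)$.
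\end{lem}

\begin{proof}
The chords vanish on $N(\C\Gamma)$, so transport does not change this nerve. Consider the subspace $\gamma\boxtimes N_2\cong P$ of $N_4$. By (\ref{chord}), $t_{12}$ vanishes on it and $t_{23}+t_{24}$ acts on it as $D_\gamma$. This gives the assertion about $D_\gamma$.

It also shows that the rebracketing $(12)(34)\to1(2(34))$ is trivial on this subspace. So the full turn of strand $2$ around the pair $3,4$ acts there as $\e(D_\gamma)$. In the nerve of a Hopf algebra, this braid takes $\gamma^{-1}\otimes\gamma\otimes y$, with $y$ coinvariant, to $\gamma^{-1}\otimes\gamma\otimes\gamma\cdot y$. Hence it acts as $\Ad\gamma$.
\end{proof}

\section{Free pointed Hopf algebras}

Let $\Gamma$ be an abelian group and $V=\bigoplus_{g\in\Gamma}V_g$ a graded vector space. Suppose that $\Gamma$ acts on each $V_g$. The Hopf algebra $H(V)=T(V)\#\C\Gamma$ is generated by $\Gamma$ and $V$, with
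\[\gamma v\gamma^{-1}=\gamma\cdot v,\qquad \Delta v=v\otimes1+g\otimes v\quad(v\in V_g).\]

Suppose instead that each $V_g$ carries commuting operators $D_\gamma$ which depend additively on $\gamma$. Let $P(V)$ be the Poisson algebra generated by $\C\Gamma$ and $V$, with the relations $\{\gamma,\gamma'\}=0$ and $\{\gamma,v\}=\gamma D_\gamma v$. As a commutative algebra it is $\mathrm{Sym}(\mathrm{Lie}(V))\otimes\C\Gamma$, where $\mathrm{Lie}(V)$ is the free Lie algebra. The same formula for $\Delta$ respects the relations and makes $P(V)$ a Poisson Hopf algebra.

Put $V$ in degree one. By the Poincar\'e--Birkhoff--Witt theorem, $P(V)$ and $H(V)$ have the same dimension in each degree and colour.

In the rest of this section $V$ is finite-dimensional and \emph{diagonal}. This means that it has a basis of homogeneous vectors $v$ with
\[D_\gamma v=\lambda_v(\gamma)v,\qquad \gamma\cdot v=\e(\lambda_v(\gamma))v,\]
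for homomorphisms $\lambda_v:\Gamma\to L$. We write $P=P(V)$ and $N=N(P)$.

\begin{lem}\label{spectrum}
The system $N$ is admissible.
\end{lem}

\begin{proof}
Local finiteness holds because $P$ is finitely graded. On the comodule $X=P^{\otimes k}$, with coaction $\delta$, put $Cx=x_{(-1)}\triangleright x_{(0)}$. For $k=1$ denote this operator by $\partial$.

On a Yetter--Drinfeld module over a Hopf algebra, the operator $\theta x=S(x_{(-1)})\cdot x_{(0)}$ satisfies $\delta\theta=(S^2\otimes\theta)\delta$. On the Hopf algebra itself $\theta=S^2$. For $P[\hbar]/(\hbar^2)$ we have $\theta=1-\hbar C$. Hence
\begin{equation}\label{casimir}
\delta C=(\partial\otimes1+1\otimes C)\delta .
\end{equation}
Since $S^2$ is the squared crossing on $N_2$, we also get $\partial=-t_{12}$ on $N_2=P$.

In a classical system, the total chords $t_I$ on the spaces $N_I$ commute with all chords and all maps $f_*$, and they are additive under $\boxtimes$. So $\partial$ is a derivation of all the operations of $P$. It kills $\Gamma$, and $\partial v=\lambda_v(g)v$ for a basis vector $v\in V_g$. Thus $\partial$ is diagonalizable with eigenvalues in $L$. By (\ref{chord}), on $X$ we have
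\[t_{\{1,\dots,k\}}=C-(\partial_1+\dots+\partial_k),\]
and the two terms on the right commute. It remains to find the eigenvalues of $C$.

Let $Cx=\kappa x$ with $x\ne0$. Write $\delta x=\sum p_j\otimes x_j$, where the $p_j$ are linearly independent eigenvectors of $\partial$. By (\ref{casimir}), each nonzero $x_j$ is an eigenvector of $C$ with eigenvalue in $\kappa+L$. The $x_j$ span a subcomodule $Y$. Since $P$ is pointed, the space $\{y\in Y:\delta y=\gamma\otimes y\}$ is nonzero for some $\gamma\in\Gamma$. It is stable under $C$, and $C$ acts on it as $\gamma\triangleright$, whose eigenvalues lie in $L$. Hence $\kappa\in L$.
\end{proof}

Let $N'=Z(N)$, and let $\mu_n'$ be its maps $\mu_n$. In degree zero $N'$ is the nerve of $\C\Gamma$.

\begin{lem}\label{degreeone}
The map $\mu_3'$ is surjective in degree one.
\end{lem}

\begin{proof}
Fix a basis vector $v\in V_g$. For colours $\gamma_1,\dots,\gamma_n$ put
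\[e_i=\gamma_1\otimes\dots\otimes v\gamma_i\otimes\dots\otimes\gamma_n,\qquad\lambda_i=\lambda_v(\gamma_i).\]
The corresponding component of $N_n$ vanishes unless $\gamma_1\cdots\gamma_n=g^{-1}$. In that case it is spanned by the differences $e_i-e_j$. Formula (\ref{chord}) gives
\[t_{ij}e_i=\lambda_j(e_i-e_j),\qquad t_{ij}e_k=0\quad(k\ne i,j).\]

Let $E$ be such a component of $N_3$. It has dimension two. It contains quantum products $a^{12}\gamma^{23}$ and $(\gamma')^{12}b^{23}$, where $a$ and $b$ span suitable components of $N_2$ and $\gamma,\gamma'\in\Gamma$. These products are nonzero, because $\gamma$ and $\gamma'$ are invertible. We show that they are independent.

The first product is obtained from $a\boxtimes\gamma=e_1-e_2\in N_4$ by the rebracketings
\[(12)(34)\to((12)3)4\to(1(23))4,\]
followed by multiplication of the strands $2,3$. The first rebracketing fixes $e_1-e_2$, which is a common eigenvector of $t_{13}+t_{23}$ and $t_{34}$. The second keeps it in the span of $e_1-e_2$ and $e_2-e_3$. So the product is a multiple of $e_1-e_2\in E$ at the word $(12)3$. Symmetrically, the second product is a multiple of $e_2-e_3$ at the word $1(23)$.

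Suppose that the two products span the same line, after rebracketing. The vector $e_1-e_2$ is an eigenvector of $t_{12}$, and $e_2-e_3$ is one of $t_{23}$. So the line is stable under $\sigma_1^2$ and $\sigma_2^2$. It is also stable under the central full twist, since $t_{\{1,2,3\}}$ is scalar on $E$. These three braids generate the pure braid group. By Proposition \ref{RH}(a), the line is then the same subspace of $E$ at every word. But $e_1-e_2$ and $e_2-e_3$ are not proportional, a contradiction.
\end{proof}

\begin{prop}\label{free}
For finite-dimensional diagonal $V$, both $P(V)$ and $H(V)$ are regular, and $\cQ(P(V))\cong H(V)$.
\end{prop}

\begin{proof}
Let $M_2\subset N_2'$ be the subalgebra generated by the elements of degree at most one. Put $M_n=\mu_n'(M_2^{\otimes(n-1)})$ and $M_0=M_1=\C$. By Lemma \ref{identities}(b), each $M_n$ is a subalgebra, and $M_2$ is stable under $\sigma_1$. The map $a\mapsto a^{13}$ is a homomorphism, so by Lemma \ref{degreeone} it takes $M_2$ into $M_3$.

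It now follows from Lemma \ref{identities}(a) that the family $M$ is stable under units and multiplications. By Lemma \ref{identities}(c) it is stable under the $\sigma_i$, and by local finiteness under their inverses. It is closed under $\boxtimes$, because $x\boxtimes y$ is the product of $x$ and $y$ after insertion of units.

By Theorem \ref{transport}, $M$ is therefore a classical subsystem of $N$. So $M_2$ is a Poisson subalgebra of $P$ containing $\Gamma$ and $V$, whence $M_2=P$. Since $N$ is a nerve, $M=N$. Thus every $\mu'_n$ is surjective. Both $\mu_n$ and $\mu'_n$ preserve degrees and colours, the components are finite-dimensional, and $\mu_n$ is bijective. Hence $\mu'_n$ is bijective and $P$ is regular.

Let $a\in N_2$ have colours $(\alpha,\beta)$. The coproduct $\Delta'$ of $\cQ(P)$ preserves colours, so the counit axiom gives
\begin{equation}\label{colours}
(1\otimes p)\Delta'a=a\otimes\beta,\qquad(p\otimes1)\Delta'a=\alpha^{-1}\otimes a,
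\end{equation}
just as in $P$. In particular, $\Delta'v=v\otimes1+g\otimes v$ for $v\in V_g$. Together with Lemma \ref{conj}, this yields a Hopf algebra map $H(V)\to\cQ(P)$. It is bijective in degrees zero and one, so it is onto $M_2=\cQ(P)$. Comparing dimensions in each degree and colour shows that it is an isomorphism.
\end{proof}

\section{Classification of pointed Hopf algebras}

The reduction to the free case is the same for Hopf algebras and for Poisson Hopf algebras. In the next two statements $A$ is of either kind.

\begin{lem}\label{closure}
$A$ is regular in each of the following cases:

(a) $A$ is a directed union of regular subobjects;

(b) $A$ has a filtration such that $\gr A$ is regular;

(c) $A$ is a graded quotient of a regular finitely graded object, with the same part of degree zero.

\noindent In case (b) the same subspaces form a filtration of the transport of $A$, and the associated graded object is the transport of $\gr A$.
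\end{lem}

\begin{proof}
In all cases $N(A)$ is admissible, by Proposition \ref{RH}(b) and (\ref{gr}). Let $\mu'_n$ be the maps of the transported system. In (a) they are directed unions of bijections.

In (b) they are filtered maps whose associated graded maps are bijective. So they are bijective and their inverses are filtered. This also proves the last assertion.

In (c) they are quotients of surjections, hence surjective. They preserve degrees and colours. Corresponding components of the source and the target have the same finite dimension, because $\mu_n$ is bijective. So $\mu'_n$ is bijective.
\end{proof}

\begin{prop}\label{regular}
Every object $A$ of $\cH_L$ or $\cP_L$ is regular.
\end{prop}

\begin{proof}
Step 1. The coradical filtration $F_k$ of a pointed Hopf algebra is a Hopf filtration. In the Poisson case we also have $\{F_i,F_j\}\subset F_{i+j}$. This is clear for $i=j=0$. In general, let $a\in F_i$ and $b\in F_j$. By induction on $i+j$, the element
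\[\Delta\{a,b\}=\{a_{(1)},b_{(1)}\}\otimes a_{(2)}b_{(2)}+a_{(1)}b_{(1)}\otimes\{a_{(2)},b_{(2)}\}\]
lies in $F_0\otimes A+A\otimes F_{i+j-1}$, as required. The object $\gr A$ belongs to the same category as $A$. By Lemma \ref{closure}(b), we may assume that $A$ is graded with $A_0=\C\Gamma$.

Step 2. Take a finite-dimensional graded subcoalgebra $C$, and let $\Gamma'$ be generated by its grouplike elements. The operators $\Ad\gamma$ are commuting, locally finite automorphisms of the coalgebra. In the Poisson case the $D_\gamma$ are commuting, locally finite coderivations. So we can enlarge $C$, keeping it finite-dimensional and keeping $C_0$ fixed, until it is stable under these operators for $\gamma\in\Gamma'$.

The subalgebra, or Poisson subalgebra, generated by $C$ and $\Gamma'$ is then a finitely graded subbialgebra with degree zero part $\C\Gamma'$. In particular, it is a Hopf subalgebra. These subobjects exhaust $A$. By Lemma \ref{closure}(a), we may assume that $A$ is finitely graded.

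Step 3. Let $J_k$ be spanned by the monomials in homogeneous elements, at least $k$ of which have positive degree. In the Poisson case the monomials may involve both products and brackets. The $J_k$ form a decreasing filtration of $A$, finite in each degree. The associated graded object is generated by $\C\Gamma$ and $J_1/J_2$.

We have $J_1/J_2=V\cdot\C\Gamma$, where $V$ is the subspace of colour $1$. The space $V$ is the sum of the spaces $V_g=\{v:\Delta v=v\otimes1+g\otimes v\}$. These are stable under $\Ad\Gamma$, respectively under the $D_\gamma$. So the associated graded object is a quotient of $H(V)$, respectively $P(V)$. This free object is finitely graded for the grading which $V$ inherits from $A$. By Lemma \ref{closure}(b),(c), it is enough to prove that the free object is regular.

Step 4. In each homogeneous component of each $V_g$, choose a complete flag stable under the commuting operators. These flags induce a filtration of the free object, finite in each degree. Its associated graded object is free on $\gr V$.

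The operators are diagonal on $\gr V$, with eigenvalues in $\e(L)$, respectively $L$. Since $\e:L\to\e(L)$ is an isomorphism, $\gr V$ is a union of finite-dimensional diagonal spaces as in Section 4. Proposition \ref{free} and Lemma \ref{closure}(a),(b) finish the proof.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $L\subset\C$ be a subgroup with $L\cap\Z=0$. Then
\[\cQ:\cP_L\longrightarrow\cH_L\]
is an equivalence of categories which preserves the underlying vector spaces and linear maps. For $P\in\cP_L$ the following hold.

(a) $P$ and $\cQ(P)$ have the same group $\Gamma$ and the same coradical filtration, and $\gr\cQ(P)=\cQ(\gr P)$.

(b) $\Ad\gamma=e^{2\pi iD_\gamma}$ for all $\gamma\in\Gamma$.

(c) The Hopf subalgebras and Hopf ideals of $\cQ(P)$ are exactly the Poisson Hopf subalgebras and Poisson Hopf ideals of $P$.
\end{thm}

\begin{proof}
By Proposition \ref{regular}, both categories consist of regular objects. We must show that transport exchanges them.

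Let $A$ belong to one of them, and let $A'$ be its transport. By Lemma \ref{closure}, the coradical filtration $F_k$ of $A$ is a filtration of $A'$. Its term $F_0$ is $\C\Gamma$ with the usual structure, and with zero bracket in the Poisson case. Hence $A'$ is pointed with the same group $\Gamma$, and $F_k$ is contained in the $k$-th term of the coradical filtration of $A'$.

Lemma \ref{conj} now gives (b), and shows that $A'$ belongs to the other category. Exchanging $A$ and $A'$ gives the opposite inclusion of filtrations, and so (a). Both categories are closed under subobjects and quotients, which gives (c).
\end{proof}

\begin{ex}
Let $\lambda\in\C\setminus\mathbb Q$, $L=\Z\lambda$ and $q=\e(\lambda)$. Let $P=\C[K^{\pm1},E,F]$ be the algebra of functions on the dual Poisson group of $SL(2)$. Here $K$ is grouplike and
\begin{gather*}
\Delta E=E\otimes1+K\otimes E,\qquad\Delta F=F\otimes K^{-1}+1\otimes F,\\
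D_KE=2\lambda E,\qquad D_KF=-2\lambda F,\qquad\{E,F\}=K-K^{-1}.
\end{gather*}
It is a quotient of $P(V)$, with $V$ spanned by $E$ and $FK$. So $\cQ(P)$ has generators with the same coproducts, on which $\Ad K$ acts by $q^{\pm2}$.

The commutator $[E,F]$ is skew-primitive and commutes with $K$. By Theorem \ref{main}(a) it equals $c(K-K^{-1})$ for some $c$. There are no further relations, since a coalgebra map which is injective on the first term of the coradical filtration is injective. Finally $c\ne0$, because $P$ has no Poisson Hopf retraction onto $\C\Gamma$. Thus $\cQ(P)\cong U_q(sl(2))$.
\end{ex}

\begin{cor}\label{indep}
For $q\in\C^*$ not a root of unity, consider the pointed Hopf algebras whose grouplike elements commute and act locally finitely with eigenvalues in $q^{\Z}$. Up to an equivalence which preserves vector spaces and coradical filtrations, their category does not depend on $q$.
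\end{cor}

\begin{proof}
Write $q=\e(\lambda)$. The category is $\cH_{\Z\lambda}\simeq\cP_{\Z\lambda}$. Multiplying the bracket by $\lambda'/\lambda$ identifies $\cP_{\Z\lambda}$ with $\cP_{\Z\lambda'}$.
\end{proof}

\begin{rem}
Multiplying the bracket of $P$ by $s$ gives a Hopf structure on the same vector space whenever $sL\cap\Z=0$. By construction, the structure constants are meromorphic in $s$. For the coproduct, note that $\mu_3'$ is inverted on a given vector in finitely many steps along the filtration, each within a finite-dimensional space. The Taylor expansion at $s=0$ is the formal quantization of \cite{PS}, with $ab-ba=2\pi is\{a,b\}+O(s^2)$. In this sense $P$ is the classical limit of $\cQ(P)$.
\end{rem}

\section{Relations with finite-dimensional Lie bialgebras}

\begin{thm}\label{growth}
Let $P\in\cP_L$ have a finitely generated group $\Gamma$. Then $\GK\cQ(P)=\GK P$. This number is an integer or infinite. If it is finite, both algebras are finitely generated.
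\end{thm}

\begin{proof}
Write $\gr P=B_0\#\C\Gamma$ and $\gr\cQ(P)=B\#\C\Gamma$, where $B_0$ and $B$ are the subalgebras of colour $1$. By Theorem \ref{main}(a) and the argument for (\ref{colours}), they are the same graded vector space. The algebra $B_0$ is a connected graded commutative Hopf algebra. So it is a polynomial algebra, say in $d\le\infty$ variables.

Let $P'\subset\gr P$ be generated by $\Gamma$ and a finite-dimensional subcoalgebra, as in Step 2 of Proposition \ref{regular}. Define $B'_0$, $B'$ and $d'$ for $P'$ in the same way. The Poisson algebra $P'$ is generated in degrees $\le m$ for some $m$. The elements of these degrees generate a Hopf subalgebra of $\cQ(P')$, and by Theorem \ref{main}(c) it is the whole of $\cQ(P')$. So $B'$ is finitely generated. It has the Hilbert series of $B'_0$, whence $\GK B'=d'$.

If $d=\infty$, the numbers $d'$ have no finite bound. Passing to $\gr$ does not increase the Gelfand--Kirillov dimension, so both dimensions are infinite.

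If $d<\infty$, we may take $P'=\gr P$. Then $B$ and $B_0$ are finitely generated, and hence so are $\cQ(P)$ and $P$. Zhuang \cite{Z} proved that a pointed Hopf algebra $H$ with $\gr H=B\#\C\Gamma$ and $B$ finitely generated satisfies $\GK H=\GK B+\GK\C\Gamma$. So both dimensions equal $d+\operatorname{rank}\Gamma$.
\end{proof}

Let $G$ be a connected affine Poisson algebraic group with Lie bialgebra $\fg$. The differentials of its characters form a lattice $X(G)$ in the Lie algebra $\fg^*$.

\begin{cor}\label{groups}
The assignment $G\mapsto\cQ(\C[G])$ is a bijection between the isomorphism classes of

(a) connected solvable affine Poisson algebraic groups $G$ of dimension $n$ and rank $r$, such that the elements of $X(G)$ commute and their adjoint operators on $\fg^*$ have eigenvalues in $L$;

(b) Hopf algebras in $\cH_L$ of Gelfand--Kirillov dimension $n$ with $\Gamma\cong\Z^r$.
\end{cor}

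\begin{proof}
By Theorems \ref{main} and \ref{growth}, the algebras in (b) correspond to the finitely generated $P=\C[G]$ in $\cP_L$ with $\dim G=n$ and $\Gamma\cong\Z^r$. The algebra $\C[G]$ is pointed with $\Gamma\cong\Z^r$ exactly when $G$ is connected and solvable of rank $r$. It remains to translate the conditions defining $\cP_L$.

The element $\gamma^{-1}\gamma'^{-1}\{\gamma,\gamma'\}$ is primitive. So it vanishes if and only if its differential $[d\gamma,d\gamma']$ does. Suppose that all these elements vanish. Then $D_\gamma$ is $\C\Gamma$-linear and acts on $\gr P$ through the finite-dimensional components of $B_0$. Hence it is locally finite on $P$.

Let $I$ be the augmentation ideal. On $I^k/I^{k+1}=\mathrm{Sym}^k\fg^*$ the operator $D_\gamma$ is induced by $\operatorname{ad}d\gamma$, and $\bigcap I^k=0$. So the eigenvalues of $D_\gamma$ lie in $L$ if and only if those of $\operatorname{ad}d\gamma$ do.
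\end{proof}

\begin{rem}
Suppose that $\fg^*\cong sl(m)$ in Corollary \ref{groups}. By \cite[Section 2]{SP}, the classical double is $sl(m,\C[\varepsilon])$ with $\varepsilon^2=0$, or $sl(m)\oplus sl(m)$. Since $\fg$ is solvable, the cobracket comes from a solvable quasi-Frobenius subalgebra in the first case, and from the empty Belavin--Drinfeld triple \cite{BD} in the second. For the other triples $\fg$ is not solvable, so they lie outside the pointed theory developed here.
\end{rem}

\begin{rem}
Roots of unity cannot be allowed in Theorem \ref{main}. The Taft algebras are finite-dimensional, pointed and not cosemisimple, whereas every finite-dimensional commutative Hopf algebra over $\C$ is cosemisimple.
\end{rem}

\end{document}
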